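\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\Lip}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\oH}{\overline H}
\newcommand{\oZ}{\overline Z}
\newcommand{\uno}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Exact correctors in the stationary ergodic setting]{Exact correctors for stationary ergodic Hamilton--Jacobi equations:\\ the planar case and a counterexample in higher dimension}
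\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a convex stationary ergodic Hamiltonian on the plane, we determine the slopes $P$ for which the cell problem has an exact corrector on the given probability space. Apart from at most two values of $P$, this happens if and only if $P$ is an extreme point of its sublevel of the effective Hamiltonian or a random Aubry set is nonempty. At extreme points outside the flat part, the corrector is unique and is the limit of the discounted approximations. No mixing is assumed. In every dimension $N\geq3$ we construct a smooth almost periodic Riemannian metric for which no $P\neq0$ has a corrector.
\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the existence of exact correctors for convex Hamilton--Jacobi equations in a random medium. We show that the answer depends on the dimension. In the plane there is a general existence and uniqueness theorem, while from dimension three on correctors can be absent for all nonzero slopes.

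Let $H(x,p,\omega)$ be a continuous Hamiltonian, convex and superlinear in $p$, and stationary with respect to an ergodic action of $\R^N$ on a probability space $\Omega$. Let $\oH$ be its effective Hamiltonian \cite{RT,So}. An {\em exact corrector} for the slope $P$ is a random viscosity solution of
\begin{equation}\label{cell}
H(x,P+Dv(x,\omega),\omega)=\oH(P)\qquad\hbox{in $\R^N$}
\end{equation}
which has stationary increments and is sublinear at infinity. In periodic media one exists for every $P$. Lions and Souganidis \cite{LS} discovered that this fails in random ones.

Davini and Siconolfi \cite{DS1} proved that, when $N=1$, correctors can be missing only in the interior of the {\em flat part}, that is, of the set of minimizers of $\oH$. In \cite{DS} they developed the metric method in any dimension. They showed that in the interior of the flat part a corrector exists exactly when the classical Aubry set is nonempty, and they pointed to the general existence question as a relevant open problem; see also \cite{DS2}.

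Cardaliaguet and Souganidis \cite{CS} later treated the extreme points of the sublevels of $\oH$. By a weak compactness argument they obtained, for almost every $\omega$, a sublinear solution of \eqref{cell}. The construction gives stationarity only on an enlargement of $\Omega$, so the solution is not known to be a stationary function of the medium. We call such an object a {\em generalized corrector}.

The same difficulty is familiar in first--passage percolation, where correctors are called Busemann functions and generalized ones were built in \cite{DH}. It has been overcome for several planar models \cite{AH,BCK,JRS}. These works use independence, or a finite energy condition, to make geodesics coalesce. Such a tool is not available in a general ergodic medium.

Our first result, Theorem \ref{plane}, concerns $N=2$. Let $\oZ$ be the sublevel $\{\oH\leq\oH(P)\}$. If $P$ is an extreme point of $\oZ$ and $\oZ$ has interior points, then an exact corrector exists on $\Omega$ itself. Outside the flat part it is moreover unique, and the normalized solutions of the discounted equations converge to it in probability. If $P$ is not an extreme point, a corrector exists if and only if a random Aubry set $\A_P$ is nonempty. The only slopes we leave undecided are the extreme points of a flat part reduced to a segment or to a point.

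Our second result, Theorem \ref{space}, shows that there is no such existence theorem for $N\geq3$. We construct a smooth almost periodic function $V$, bounded between positive constants, such that $H=|p|^2/V^2$ has no exact corrector for any $P\neq0$. Hence the enlargement of $\Omega$ in \cite{CS} cannot be avoided in general.

Uniqueness in the plane rests on the following observation. If $P$ is extreme, the difference of two generalized correctors has arbitrarily small variation per unit length along suitable curves running in any prescribed direction. On the other hand, each oscillation of this difference is carried backwards by minimizing curves, and in the plane it must then be seen by every transversal. This is a form of the path crossing argument of first--passage percolation \cite{AW}; for periodic metrics on the plane, compare \cite{Ba}. Applied to two conditionally independent copies of a generalized corrector, uniqueness yields measurability.

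In dimension three, two networks of minimizing curves can interlace without meeting. We use a pair of such networks, repeated at all scales, each of which generates a solution. They look alike, and no stationary rule can choose between them or combine them. To obtain a Riemannian metric we borrow the device of Hedlund \cite{He}.

The paper is arranged as follows. Section \ref{pre} contains the assumptions and the results we quote. In Section \ref{gen} we introduce generalized correctors and the random Aubry set. Section \ref{pl} is devoted to the two planar arguments, and Section \ref{ap} to the almost periodic metric. The final results are stated and proved in Section \ref{final}, which closes with an example. The Appendix contains a proof, under our assumptions, of the theorem from \cite{CS} that we need.

\section{Preliminaries}\label{pre}

We use the following symbols.
\[
\begin{array}{ll}
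B_R(x),\ B_R & \hbox{the closed balls of radius $R$ about $x$ and about $0$}\\
|\cdot|,\ |\cdot|_1,\ |\cdot|_\infty & \hbox{the Euclidean, $\ell^1$ and $\ell^\infty$ norms}\\
e_1,\dots,e_N;\ \uno & \hbox{the canonical basis; the vector $(1,\dots,1)$}\\
\Var & \hbox{the total variation of a function of one variable}
\end{array}
\]
Curves are Lipschitz continuous, and (sub)solutions are meant in the viscosity sense.

Let $(\tau_z)_{z\in\R^N}$ be a jointly measurable, measure preserving and ergodic action on a probability space $(\Omega,\mathcal F,\PP)$. Our assumptions are those of \cite{DS}:
\begin{itemize}
\item[(H1)] $\omega\mapsto H(\cdot,\cdot,\omega)$ is measurable with values in $C(\R^N\times\R^N)$;
\item[(H2)] $H$ is convex in $p$;
\item[(H3)] $H(x,p,\omega)$ lies between two fixed superlinear functions of $|p|$;
\item[(H4)] the minimizers of $H(x,\cdot,\omega)$ form a set without interior points;
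\item[(H5)] $H(x+z,p,\omega)=H(x,p,\tau_z\omega)$.
\end{itemize}

A Lipschitz random function $v$ has {\em stationary increments} if, for each $z$, the function $v(\cdot+z,\omega)-v(\cdot,\tau_z\omega)$ is a.s.\ constant in space. It is {\em admissible} if in addition $v(x,\omega)=o(|x|)$ a.s.; by \cite[Theorem 3.8]{DS} this amounts to $\EE(Dv)=0$. Thus an exact corrector is an admissible function solving \eqref{cell} a.s. A closed random set $K$ is {\em stationary} if, for each $z$, $K(\tau_z\omega)=K(\omega)-z$ a.s. By ergodicity it is then either a.s.\ empty or a.s.\ nonempty. We often omit $\omega$.

Let $c_f$ be the least $a$ for which $H(x,Dv,\omega)=a$ has a subsolution, $\omega$ being fixed. It is a.s.\ constant. For $a\geq c_f$ set
\[
\sigma_a(x,q)=\max\{\langle p,q\rangle: H(x,p,\omega)\leq a\},\qquad
S_a(y,x)=\inf_\xi\int\sigma_a(\xi,\dot\xi)\,dt,
\]
where $\xi$ runs from $y$ to $x$, and put $\oZ_a=\{\oH\leq a\}$. The {\em classical Aubry set} $\A_f$ consists of the base points of loops with Euclidean length at least $1$ and arbitrarily small $\sigma_{c_f}$--length. It is a closed stationary random set. The next statement collects facts from \cite[Sections 4--6]{DS} and \cite{FS}.

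\begin{theorem}\label{known}
Let $a\geq c_f$. The following holds a.s.\ for the equation $H(x,Dv,\omega)=a$.
\begin{itemize}
\item[(i)] A function $v$ is a subsolution if and only if $v(x)-v(y)\leq S_a(y,x)$ for all $x,y$.
\item[(ii)] As $\eps\to0$, $\eps S_a(y/\eps,x/\eps)$ converges locally uniformly to $\phi_a(x-y)$, where $\phi_a$ is the support function of the compact convex set $\oZ_a$.
\item[(iii)] Suppose that $a>c_f$ or $\A_f=\emptyset$. If $u$ is a solution, $U$ is a bounded open set and $x\in U$, then $u(x)-u(y)=S_a(y,x)$ for some $y\in\partial U$.
\item[(iv)] If $v$ is a subsolution and $K$ is closed and nonempty, then $\inf_{y\in K}\{v(y)+S_a(y,\cdot)\}$ is a subsolution, and a solution outside $K$. It is admissible when $v$ is admissible and $K$ is a stationary random set.
\end{itemize}
Furthermore $\min\oH=c_f$, and \eqref{cell} has admissible subsolutions for every $P$. If $\oH(P)=c_f$ and $\A_f\neq\emptyset$ a.s., then $P$ has an exact corrector.
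\end{theorem}

We give a name to the condition under which (iii) applies to \eqref{cell}:
\begin{equation}\tag{C}\label{C}
\oH(P)>c_f,\qquad\hbox{or}\qquad \A_f=\emptyset\ \hbox{ a.s.}
\end{equation}

Replacing $H$ by $H(x,P+p,\omega)$ translates $\oH$ and does not affect $c_f$ or $\A_f$. In Sections \ref{gen} and \ref{pl} and in the Appendix we therefore take $P=0$. We write $c=\oH(0)$, drop the subscript from $\sigma_c,S_c,\phi_c,\oZ_c$, and consider (sub)solutions of $H=c$.

The {\em defect} of a subsolution $v$ is
\[
\Delta_v(y,x)=S(y,x)-v(x)+v(y)\geq0 .
\]
For two subsolutions $u$ and $v$ we have
\begin{equation}\label{diff}
(v-u)(y)-(v-u)(x)=\Delta_v(y,x)-\Delta_u(y,x).
\end{equation}
By the definition of $S$, for every $\eps>0$ there is a curve from $y$ to $x$ all of whose points $z$ satisfy
\begin{equation}\label{path}
\Delta_v(y,z)+\Delta_v(z,x)<\Delta_v(y,x)+\eps .
\end{equation}

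\section{Generalized correctors and the random Aubry set}\label{gen}

For $\lambda>0$ let $v_\lambda$ be the unique bounded solution of the discounted equation
\begin{equation}\label{disc}
\lambda v_\lambda+H(x,P+Dv_\lambda,\omega)=0\qquad\hbox{in $\R^N$}.
\end{equation}
By (H3), these functions and the subsolutions of \eqref{cell} have a common Lipschitz constant $\kappa$. Let $\Lip$ be the compact metrizable space of $\kappa$--Lipschitz functions vanishing at $0$, with locally uniform convergence. Translations act on $\Omega\times\Lip$ by
\[
\widehat\tau_z(\omega,u)=\big(\tau_z\omega,\,u(\cdot+z)-u(z)\big).
\]

\begin{definition}
A {\em generalized corrector} is a probability measure $\mu=\PP(d\omega)\,\mu_\omega(du)$ on $\Omega\times\Lip$, invariant under every $\widehat\tau_z$, such that $\mu$--a.s.\ $u$ is a sublinear solution of \eqref{cell}.
\end{definition}

Exact correctors vanishing at $0$ correspond to the generalized ones for which $\mu_\omega$ is a.s.\ a Dirac mass. The following result is due in substance to Cardaliaguet and Souganidis \cite{CS}; see the Appendix.

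\begin{prop}\label{weak}
Let $0$ be an extreme point of $\oZ$. Every sequence $\lambda\to0$ has a subsequence along which, for some generalized corrector $\mu$,
\begin{equation}\label{young}
\EE\, F\big(\omega,v_\lambda-v_\lambda(0)\big)\longrightarrow\int F\,d\mu
\end{equation}
for all bounded $F$ which are measurable in $\omega$ and continuous in $u$.
\end{prop}

We turn to the Aubry set. For an admissible subsolution $v$ and $T>0$ put
\[
m^v_T(x)=\min_{|y-x|=T}\Delta_v(y,x),\qquad
K_v=\{x: m_T^v(x)=0\ \hbox{ for all $T>0$}\}.
\]
The functions $m_T^v$ are continuous and stationary, and they are nondecreasing in $T$ by \eqref{path}. So $K_v$, being the zero set of $\sum_n2^{-n}\min\{1,m^v_n\}$, is a closed stationary random set \cite[Proposition 3.1]{DS}.

\begin{lemma}\label{minimal}
There is an admissible subsolution $v^*$ such that $K_{v^*}\subset K_v$ a.s.\ for every admissible subsolution $v$.
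\end{lemma}

\begin{proof}
Let $(v_n)_{n\geq1}$ be a maximizing sequence for $\EE\min\{1,\dist(0,K_v)\}$, with $v_n(0)=0$. Then $v^*=\sum2^{-n}v_n$ is an admissible subsolution with $\Delta_{v^*}=\sum2^{-n}\Delta_{v_n}$. Hence $K_{v^*}\subset K_{v_n}$ for all $n$, and $v^*$ is a maximizer.

Given $v$, the set $K_{(v+v^*)/2}$ is contained in $K_v\cap K_{v^*}$. By maximality and stationarity, its truncated distance function agrees a.s.\ with that of $K_{v^*}$ at all rational points. The two sets therefore coincide.
\end{proof}

\begin{definition}
The {\em random Aubry set} $\A_P$ is $K_{v^*}$ if $\oH(P)>c_f$, and $K_{v^*}\cup\A_f$ if $\oH(P)=c_f$.
\end{definition}

A random Aubry set was first introduced in \cite{DS2}, as a source for the Lax formula. The version above serves the same purpose.

\begin{prop}\label{lax}
If $\A_P\neq\emptyset$ a.s., an exact corrector exists.
\end{prop}

\begin{proof}
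By Theorem \ref{known} we may assume that $K=K_v$ is nonempty, where $v=v^*$. The function $u=\inf_{y\in K}\{v(y)+S(y,\cdot)\}$ is admissible. Let $x\in K$ and $T>0$. For $n>T$ choose $y_n$ with $|y_n-x|=n$ and $\Delta_v(y_n,x)=0$. By \eqref{path} and compactness there is $z_n\in\partial B_T(x)$ with $\Delta_v(y_n,z_n)=\Delta_v(z_n,x)=0$. In particular $m^v_{n-T}(z_n)=0$.

A limit point $z$ of $(z_n)$ thus lies in $K\cap\partial B_T(x)$ and has $\Delta_v(z,x)=0$. Consequently $v(z)+S(z,\cdot)\leq v(x)+S(x,\cdot)$. Since $T$ is arbitrary, $u$ does not change when an open ball is removed from $K$. By Theorem \ref{known}(iv), $u$ is a solution in every open ball.
\end{proof}

\section{The cell problem in the plane}\label{pl}

Throughout this section $N=2$ and condition \eqref{C} holds.

\begin{theorem}\label{unique}
Suppose that $\oZ$ has interior points and that $0$ is an extreme point of $\oZ$. If $\mu,\mu'$ are generalized correctors, then $\mu_\omega$ and $\mu'_\omega$ are a.s.\ the same Dirac mass.
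\end{theorem}

\begin{proof}
We give the triple $(\omega,u,u')$ the law $\PP(d\omega)\,\mu_\omega(du)\,\mu'_\omega(du')$, which is translation invariant. Probabilities and expectations refer to this law. It suffices to prove that $w=u-u'$ vanishes identically a.s.

\smallskip
{\em Step 1: curves along which $w$ varies little.} For $\rho\geq|x-y|$, let $d_\rho(y,x)$ be the minimum of $\Var(w\circ\xi)$ over the $\rho$--Lipschitz curves $\xi:[0,1]\to\R^2$ from $y$ to $x$. It is lower semicontinuous in $w$, hence measurable, and at most $2\kappa|x-y|$. As $\rho\to\infty$ it decreases to a symmetric semidistance $d$.

By \eqref{diff}, $|w(x)-w(y)|\leq\Delta_u(y,x)+\Delta_{u'}(y,x)$. We sum this inequality over the partitions of a curve $\xi$ from $y$ to $x$ and get
\[
\Var(w\circ\xi)\leq2\int\sigma(\xi,\dot\xi)\,dt-(u+u')(x)+(u+u')(y).
\]
Therefore $d\leq\Delta_u+\Delta_{u'}$. For any $q$ we have $d(0,Le_1)\leq d(0,Lq)+d(Le_1,Lq)$. Theorem \ref{known}(ii) and the sublinearity of $u,u'$ give a.s.
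\[
\limsup_{L\to\infty}\frac{d(0,Le_1)}L\leq2\psi(e_1),\qquad
\psi(e):=\inf_q\{\phi(q)+\phi(q-e)\}.
\]
The function $\psi$ is nonnegative, convex and positively homogeneous, and $\psi(e)\leq\min\{\phi(e),\phi(-e)\}$. It is thus the support function of a subset of $\oZ\cap(-\oZ)$. This intersection is $\{0\}$, because $0$ is extreme. Hence $\psi=0$. By dominated convergence, for every $\eta>0$ there are $L$ and $\rho$ with
\begin{equation}\label{cheap}
\EE\, d_\rho(0,Le_1)\leq\eta L .
\end{equation}

\smallskip
{\em Step 2: high and low curves.} Some disc $B_{\delta_0}(P_0)$ lies in $\oZ$, and $|P_0|\geq\delta_0>0$. After a rotation, which does not affect Step 1, we may suppose $P_0=-|P_0|e_2$. Then $\phi(-y)\geq|P_0|y_2+\delta_0|y|$. So $\phi(-y)\geq\delta_0|y|/2$ outside the downward cone
\[
\mathcal C=\{y: y_2\leq-\delta|y|\},\qquad \delta=\frac{\delta_0}{2|P_0|}\leq\frac12 .
\]
For fixed $x$, both $\Delta_u(y,x)$ and $\Delta_{u'}(y,x)$ equal $\phi(-y)+o(|y|)$. Their sublevels are therefore contained in $\mathcal C$, up to a bounded set.

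Assume that $w\not\equiv0$ with positive probability. Then there are deterministic $z$, $\eps>0$ and $r>|z|$ such that the following event $E$ has probability $p>0$:
\begin{itemize}
\item $|w(z)-w(0)|\geq3\eps$;
\item for $x\in\{0,z\}$, the sets $\{\Delta_u(\cdot,x)<\eps\}$ and $\{\Delta_{u'}(\cdot,x)<\eps\}$ lie in $B_r\cup\mathcal C$.
\end{itemize}
By Theorem \ref{known}(iii) and \eqref{path}, each of these sets contains curves joining $x$ to arbitrarily distant points. By \eqref{diff}, $w\leq w(x)+\eps$ on the first set and $w\geq w(x)-\eps$ on the second.

Let $J$ be the open interval with endpoints $w(0),w(z)$, shortened by $\eps$ at each end. On $E$ we have $|J|\geq\eps$. Moreover, there are two curves in $B_r\cup\mathcal C$ which start in $B_r$ and descend as far as we like: a {\em high} one, on which $w\geq\sup J$, and a {\em low} one, on which $w\leq\inf J$.

Put $\ell=3r/\delta$. Call $j\in\{1,\dots,n\}$ {\em active} if the translate of $E$ to the point $j\ell e_1$ occurs, and let $J_j$ be the corresponding interval of values of $w$.

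\smallskip
{\em Step 3: crossings.} Fix $\eta>0$, take $L,\rho$ as in \eqref{cheap}, and set $M=2\rho+r+2$. Choose an integer $m_0>M/(\delta L)$. Consider the points
\[
p_m=mLe_1-(\rho+r+1)e_2,\qquad -m_0\leq m\leq\lceil n\ell/L\rceil+m_0 .
\]
Let $\gamma$ join them in order, by curves realizing $d_\rho(p_m,p_{m+1})$. It lies in the strip $-M<y_2<-r$.

Given $s\in\R$, let $j_1<\dots<j_k$, with $k=k(s)$, be the active indices for which $s\in J_j$. We claim that $w\circ\gamma$ takes the value $s$ at least $k-1$ times.

Attach to $j_i$ a high curve $\xi_i$ if $i$ is odd and a low one if $i$ is even, and stop it when it first meets the line $y_2=-M$. Consecutive curves are disjoint, since $w-s$ has opposite signs on them. Extend $\xi_i$ from its initial point, by a vertical segment, up to the line $y_2=r+1$. Call the result $\widehat\xi_i$. In the region $y_2\geq-r$ it satisfies $|y_1-j_i\ell|\leq r/\delta$. Hence $\widehat\xi_i$ and $\widehat\xi_{i+1}$ are still disjoint, and their upper ends are ordered from left to right.

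Each $\widehat\xi_i$ joins the two sides of the strip $\Sigma=\R\times[-M,r+1]$, so it meets every curve that traverses $\Sigma$ from left to right. It satisfies $|y_1-j_i\ell|\leq M/\delta$, so $\gamma$ starts on its left and ends on its right. Let $t_i$ be the first time $\gamma$ meets $\widehat\xi_i$. As $\gamma$ stays below $y_2=-r$, the point $\gamma(t_i)$ is on $\xi_i$.

Suppose $t_{i+1}<t_i$. Follow $\gamma$ up to time $t_{i+1}$, then $\widehat\xi_{i+1}$ to its upper end, then the upper side of $\Sigma$ to the right. This traverses $\Sigma$ without meeting $\widehat\xi_i$, which is impossible. Thus $t_1<\dots<t_k$. The sign of $w\circ\gamma-s$ alternates at these times, and the claim follows.

The variation of a continuous function is the integral over $s$ of the number of times it takes the value $s$. Therefore
\[
\sum_m d_\rho(p_m,p_{m+1})\geq\int(k(s)-1)^+ds
\geq\eps\,\#\{\hbox{active indices}\}-\osc_{B_{n\ell+r}}w .
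\]
We take expectations, divide by $n$ and let $n\to\infty$. The last term disappears, as $w$ is Lipschitz and sublinear, and we obtain $\eta\ell\geq\eps p$. This is absurd, because $\eta$ was chosen after $\ell,\eps,p$.
\end{proof}

At the remaining points of $\oZ$, the converse of Proposition \ref{lax} holds.

\begin{theorem}\label{face}
Suppose that $0$ is not an extreme point of $\oZ$. If an exact corrector exists, then $K_v\neq\emptyset$ a.s.\ for every admissible subsolution $v$.
\end{theorem}

\begin{proof}
Let $u$ be a corrector, and assume that $K_v=\emptyset$ a.s. After a rotation, $\pm2\beta e_2\in\oZ$ for some $\beta>0$. Theorem \ref{known} provides subsolutions $v_\pm$ with stationary increments such that $v_\pm(x)=\pm2\beta x_2+o(|x|)$. We normalize all these functions to vanish at $0$, and set
\[
f_\pm=\tfrac12(v+v_\pm)-u,\qquad g=\tfrac12(f_+-f_-),\qquad
F_s=\min\{f_+-s,\,f_-+s\}.
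\]
Then $F_s(x)=-|\beta x_2-s|+o(|x|)$, uniformly in $s\in\R$. By \eqref{diff},
\begin{equation}\label{gain}
\Delta_u(y,x)=0\quad\Longrightarrow\quad
f_\pm(y)\geq f_\pm(x)+\tfrac12\Delta_v(y,x).
\end{equation}
Consider the Lipschitz function $M(t,s)=\max\{F_s(x): x_1=t\}$. We estimate its variation in $t$ in two incompatible ways.

\smallskip
{\em Upper bound.} Let $t'<t<t''$ and let $x$ realize $M(t,s)$. By Theorem \ref{known}(iii) and \eqref{gain}, the boundary of $(t',t'')\times(-R,R)$ contains a point $y$ with $F_s(y)\geq F_s(x)$. For large $R$ this point must be on a vertical side. Hence $M(\cdot,s)$ is quasiconvex, and its variation on an interval is at most twice its oscillation. The asymptotics of $F_s$ give $M(t,s)=o(n)$ uniformly for $|t|\leq2n$, $|s|\leq3\kappa n$. Consequently
\begin{equation}\label{small}
\int_{-3\kappa n}^{3\kappa n}\Var_{[-2n,2n]}M(\cdot,s)\,ds=o(n^2)\qquad\hbox{a.s.}
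\end{equation}

\smallskip
{\em Lower bound.} Given $T,r>0$ and $0<\eps\leq1/2$, call a point $x$ {\em marked} if
\begin{itemize}
\item[(a)] $\min\{f_+(y)-f_+(x),\,f_-(y)-f_-(x)\}\leq0$ whenever $y_1=x_1$;
\item[(b)] $|g(y)-g(x)|\geq1$ whenever $y_1=x_1$ and $|y-x|\geq r$;
\item[(c)] $m^v_T(x)\geq6\eps$.
\end{itemize}
A point realizing $M(0,0)$ satisfies (a). It satisfies (b) for large $r$, since $g(y)=\beta y_2+o(|y|)$. It satisfies (c) for large $T$ and small $\eps$, since $K_v=\emptyset$. We can thus fix $T,r,\eps$ so that the segment $\{0\}\times[-r,r]$ contains a marked point with positive probability.

Let $X_n$ be the number of translates of this segment, by vectors $(3Ti,3rj)\in[0,n]^2$ with $i,j\in\Z$, that contain a marked point. Conditions (a)--(c) involve only stationary quantities, so $\liminf\EE(X_n)/n^2>0$. Select one marked point in each of these translates.

If $x$ is marked, (a) says that $M(x_1,g(x))=F_{g(x)}(x)$. Choose $y\in\partial B_T(x)$ with $\Delta_u(y,x)=0$. By (c) and \eqref{gain}, $f_\pm(y)\geq f_\pm(x)+3\eps$. Hence
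\[
M(y_1,s)-M(x_1,s)\geq\eps\qquad\hbox{for $|s-g(x)|<\eps$}.
\]
By (b), the rectangles $[x_1-T,x_1+T]\times(g(x)-\eps,g(x)+\eps)$ of the selected points are disjoint. For large $n$, the integral in \eqref{small} is therefore at least $2\eps^2X_n$. So the bounded random variables $X_n/n^2$ tend to $0$ a.s., a contradiction.
\end{proof}

\section{An almost periodic metric}\label{ap}

In this section $N\geq3$. The letter $C$ denotes constants that depend only on $N$ and on the functions $\Psi,b_i$ below. We fix a number $\Lambda\geq3$, large compared with these constants.

\subsection*{Two grids}
Let $G^+$ be the set of points having at least $N-1$ even integer coordinates, and let $G^-=G^++\uno$. These grids of lines are disjoint, because $N\geq3$. Their vertices together form the lattice $\Gamma=2\Z^N\cup(2\Z^N+\uno)$. Fix a smooth $\Gamma$--periodic function $\chi$, with $0\leq\chi\leq1$, whose zero set is $G^+\cup G^-$.

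For $k\geq1$ let $\rho_k=2^{-k}/(32N)$. Choose smooth, even, $2$--periodic functions $h_1,h_2,h_3$, depending on $k$, with $h_l(t+1)=-h_{4-l}(t)$. On $[0,1]$ we require them to go monotonically from $1$ to $-1$, with derivatives compactly supported in
\[
(0,\rho_k),\qquad(\tfrac12-\rho_k,\tfrac12+\rho_k),\qquad(1-\rho_k,1)
\]
respectively. The polynomial $m(t_1,t_2,t_3)=\frac12(t_1+t_2+t_3-t_1t_2t_3)$ satisfies $m(1,1,t)=1$, $m(-1,-1,t)=-1$ and $m(1,-1,t)=t$. Define
\[
f^k(x)=\sum_{l=1}^3 m\big(h_l(x_1),h_l(x_2),h_l(x_3)\big).
\]
Then $f^k=\pm3$ on $G^\pm$ and $f^k(x+\uno)=-f^k(x)$. The derivative $\partial_if^k$ vanishes near $x_i\in\Z$ and has a constant sign in between. So $|\partial_if^k|$ is smooth and $\Gamma$--periodic.

Call $x$ {\em $k$--generic} if all its coordinates are at distance at least $\rho_k$ from $\frac12\Z$. At such points $f^k\in\{-1,1\}$.

\begin{lemma}\label{mono}
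Let $x$ be $k$--generic, and let $y\in\Gamma$ satisfy $|x-y|_\infty<2$. One can go from $x$ to $y$ by $N$ segments, one in each coordinate direction, in such a way that $f^k$ is monotone along the path.
\end{lemma}

\begin{proof}
By symmetry, assume $y\in2\Z^N$. At each coordinate of $x$ we have $h_1=-1$, $h_2=\pm1$ and $h_3=1$. After permuting the first three coordinates, $h_l(x_1)=h_l(x_2)$ for all $l$.

First move $x_3$ to $y_3$. This leaves $f^k$ constant and makes $h_l(x_3)=1$. Next move $x_1$ to $y_1$. If $h_l(x_2)=1$, the $l$--th term of $f^k$ is constant. Otherwise it equals $h_l(x_1)$, which starts from its minimum and does not decrease before the next even integer $y_1$ is reached. Now $f^k=3$, and the other coordinates can be moved without changing it.
\end{proof}

\subsection*{The scales}
Put $L_0=R_0=1$. Inductively, choose $L_k$ to be an odd multiple of $L_{k-1}$, and set $\Gamma_k=L_k\Gamma$ and
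\[
g_{k,i}(x)=\frac1{L_k}\big(\Lambda^k|\partial_if^k|+\chi\big)\Big(\frac x{L_k}\Big),\qquad i=1,\dots,N.
\]
We take $L_k$ so large that
\begin{equation}\label{scales}
\rho_kL_k\geq\max\{6L_{k-1},\Lambda^k\},\qquad
\|g_{k,i}\|_{C^k}\leq2^{-k}/R_{k-1}.
\end{equation}
Then we choose $R_k\geq\max\{L_k,R_{k-1}\}$ so large that every curve $\zeta$ of diameter at least $R_k/2$, staying at distance greater than $1$ from $\Gamma_k$, satisfies
\begin{equation}\label{long}
\int L_k^{-1}\chi(\zeta/L_k)\,|\dot\zeta|\,dt>\Lambda L_k .
\end{equation}
This is possible. Indeed, remove the unit balls about $\Gamma_k$ from the $1/4$--neighborhood of $L_k(G^+\cup G^-)$. The remaining components have diameter less than $3L_k$. Every subarc of $\zeta$ of diameter $3L_k$ must then leave this neighborhood, so it contributes a fixed positive amount to the integral.

\subsection*{The metric}
We would like motion in the direction $e_i$ to cost $1+\sum_kg_{k,i}$. To achieve this with a conformal metric we use disjoint lines, as in \cite{He}. The lines $\ell_i=\frac i{N+1}\uno+\R e_i$ project to disjoint circles in $\R^N/\Z^N$, which miss the origin. Hence there is a smooth map $\Psi:\R^N\to\R^N$ such that $\Psi-\mathrm{id}$ is $\Z^N$--periodic, $\Psi(0)=0$, and $\Psi(x)=x_ie_i$ near $\ell_i$.

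Near $\ell_j$ we have $|D\Psi_i|=\delta_{ij}$. We can thus choose smooth $\Z^N$--periodic functions $b_i\geq|D\Psi_i|$, with $b_i=\delta_{ij}$ on $\ell_j$ and $\sum_ib_i\geq1$. The function
\[
V^k(x)=\sum_{i=1}^Nb_i(x)\Big(1+\sum_{j\leq k}g_{j,i}(\Psi(x))\Big)
\]
is $\Gamma_k$--periodic.

Let $\Omega$ be the inverse limit of the tori $\R^N/\Gamma_k$, with its Haar measure. The group $\R^N$ has dense image in $\Omega$, so it acts ergodically by translations. For $\omega=(\omega_k)_k$ define
\begin{equation}\label{V}
V(x,\omega)=\lim_kV^k(x+\omega_k).
\end{equation}
By \eqref{scales} the convergence is uniform, together with all derivatives, and $1\leq V\leq C$.

The Haar measure can be sampled as $\omega_k=\omega_0+n_k$. Here $\omega_0$ is uniform in $[0,1)^N$, $n_1$ is uniform in $\{0,\dots,2L_1-1\}^N$, and $n_{k+1}=n_k+2L_kd_k$ with $d_k$ uniform in $\{0,\dots,L_{k+1}/L_k-1\}^N$. The variables $\omega_0,n_1,d_1,d_2,\dots$ are independent.

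For the rest of the section we fix such a sequence and translate space by $\omega_0$. Thus
\[
V(x)=\sum_ib_i(x)V_i(\Psi(x)),\qquad V_i(x)=1+\sum_kg_{k,i}(x+n_k).
\]
Let $S$ be the distance of the metric $V|dx|$. For every curve $\xi$,
\begin{equation}\label{lower}
\int V(\xi)|\dot\xi|\,dt\geq\sum_i\int V_i(\zeta)|\dot\zeta_i|\,dt,\qquad\zeta=\Psi\circ\xi .
\end{equation}
Conversely, if $z,z'\in\Z^N$ differ only in the $i$--th coordinate, travelling along $z+\ell_i$ gives
\begin{equation}\label{upper}
S(z,z')\leq\int_{[z,z']}V_i\,ds+C .
\end{equation}

\subsection*{Distances and solutions}
Set $f_k(x)=f^k((x+n_k)/L_k)$. A {\em $k$--vertex} is a point $y$ with $y+n_k\in\Gamma_k$. Its {\em color} is $\nu=\pm1$, according as $(y+n_k)/L_k\in G^\pm$. Since the ratios of the scales are odd, a $k$--vertex is also a $j$--vertex of the same color for every $j\leq k$. In particular $f_j(y)=3\nu$ for $j\leq k$.

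On a segment parallel to $e_i$ through a $k$--vertex, the terms of $V_i$ with index $j\leq k$ vanish. Going first to the nearest $k$--vertices of color $1$ and then using \eqref{upper}, we find for all $x,y$ and $k$
\begin{equation}\label{rough}
|x-y|_1-C\leq S(y,x)\leq(1+R_k^{-1})\,|x-y|_1+CL_k .
\end{equation}

Call $x\in\Z^N$ {\em regular} if, for every $k$, all coordinates of $(x+n_k)/L_k$ are at distance at least $2\rho_k$ from $\frac12\Z$. In that case, if $|x'-x|_\infty\leq2L_{k-1}$, then $(x'+n_k)/L_k$ is $k$--generic and $f_k(x')=f_k(x)=\pm1$. Put
\[
D_k(y,x)=|x-y|_1+\sum_{j\leq k}\Lambda^j|f_j(x)-f_j(y)| .
\]

\begin{lemma}\label{dist}
We have $S\geq D_k$ on $\Z^N\times\Z^N$. If $x$ is regular, $y$ is a $k$--vertex and $|x-y|\leq3R_k$, then $S(y,x)\leq D_k(y,x)+Ck$.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{lower}, since $\Psi$ fixes $\Z^N$.

For the second, let $x^0=x$. For $1\leq j\leq k$, let $x^j$ be the $j$--vertex with the color of $y$ that is obtained by moving each coordinate of $x$ towards that of $y$ as little as possible. The sequence $x^0,\dots,x^k,y$ is monotone in each coordinate, and $|x^j-x|_\infty<2L_j$. Hence $f_j(x^{j-1})=f_j(x)$, and Lemma \ref{mono}, rescaled, joins $x^{j-1}$ to $x^j$ by $N$ segments.

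We estimate the terms of $V_i$ along these segments. Those with index less than $j$ vanish, because the corners are $(j-1)$--vertices. The term with index $j$ contributes at most $\Lambda^j|f_j(x)-f_j(y)|+2N$. Those with larger index contribute at most $2N$, by \eqref{scales}.

Finally join $x^k$ to $y$ by at most $N$ segments whose corners are $k$--vertices. Only the terms with index greater than $k$ are present there, and they contribute at most $C$. We have used at most $N(k+1)$ segments, of total length $|x-y|_1$, and \eqref{upper} concludes the proof.
\end{proof}

\begin{prop}\label{color}
Let $u$ solve $|Du|=V$ in $\R^N$. To each regular $x$ one can assign $\theta(x)\in\{-1,1\}^N$ and $\nu(x)\in\{-1,1\}$ such that
\begin{equation}\label{type}
u(x')-u(x)\leq\langle\theta(x),x'-x\rangle-\nu(x)\sum_{j\leq k}\Lambda^j\big(f_j(x')-f_j(x)\big)+Ck
\end{equation}
for all $k\geq1$ and all regular $x'$ with $|x'-x|_\infty\leq2L_k$.
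\end{prop}

\begin{proof}
Since $u$ is a solution and the metric is complete, there is a minimizing ray $\xi$ from $x$ with $u(x)-u(\xi(t))=S(\xi(t),x)$ for all $t\geq0$. Follow it until its distance from $x$ is $R_k$. By \eqref{lower} and \eqref{rough}, the integral in \eqref{long} along $\Psi\circ\xi+n_k$ is at most $CL_k$. So this part of $\Psi\circ\xi$ comes within distance $1$ of a $k$--vertex.

Let $t_k$ be the first time this happens, and $y_k$ the vertex. Then $t_k\leq t_{k+1}$, $|\xi(t_k)-y_k|\leq C$ and $|y_k-x|\leq2R_k$. As $\xi$ is minimizing, Lemma \ref{dist} gives
\[
D_{k+1}(y_{k+1},y_k)+D_{k+1}(y_k,x)-D_{k+1}(y_{k+1},x)\leq Ck .
\]
Each summand of $D_{k+1}$ gives a nonnegative contribution to the left--hand side. If $y_k$ and $y_{k+1}$ had different colors, the one containing $f_k$ would give at least $(6+2-4)\Lambda^k$. If a coordinate of $x-y_k$ and the same coordinate of $x-y_{k+1}$ had opposite signs, the $\ell^1$ norm would give at least $4\rho_kL_k\geq4\Lambda^k$. Both are impossible, $\Lambda$ being large. Hence the color $\nu(x)$ of $y_k$ and the sign vector $\theta(x)$ of $x-y_k$ do not depend on $k$.

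Now let $x'$ be as in the statement and take $y=y_{k+1}$. By Lemma \ref{dist},
\[
u(x')-u(x)\leq S(y,x')-S(y,x)+C\leq D_{k+1}(y,x')-D_{k+1}(y,x)+Ck .
\]
Both $x-y$ and $x'-y$ have sign vector $\theta(x)$, and $f_{k+1}(x')=f_{k+1}(x)$. Moreover $|f_j-f_j(y)|=3-\nu(x)f_j$ at $x$ and $x'$, for $j\leq k+1$. This is \eqref{type}.
\end{proof}

\section{Final results}\label{final}

We return to a general slope $P$, and begin with the plane.

\begin{theorem}\label{plane}
Let $N=2$ and let $H$ satisfy {\rm(H1)--(H5)}. Let $P\in\R^2$ and $a=\oH(P)$.
\begin{itemize}
\item[(i)] If $P$ is not an extreme point of $\oZ_a$, an exact corrector exists if and only if $\A_P\neq\emptyset$ a.s.
\item[(ii)] Suppose that $P$ is an extreme point of $\oZ_a$ and that $\oZ_a$ has interior points, as is always the case when $a>c_f$. Then an exact corrector $v$ exists.
\item[(iii)] In the situation of {\rm(ii)}, suppose that $a>c_f$ or that $\A_f=\emptyset$ a.s. Then $v$ is unique up to adding a random constant, and the solutions of \eqref{disc} satisfy
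\[
v_\lambda-v_\lambda(0)\longrightarrow v-v(0)\qquad\hbox{as $\lambda\to0$,}
\]
locally uniformly in probability.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Sufficiency is Proposition \ref{lax}. If $\A_P=\emptyset$ a.s., then \eqref{C} holds and $K_{v^*}=\emptyset$ a.s. By Theorem \ref{face} there is no corrector.

(ii), (iii) If \eqref{C} fails, a corrector exists by Theorem \ref{known}. If it holds, Proposition \ref{weak} provides a generalized corrector. By Theorem \ref{unique} it is the only one, and it comes from an exact corrector $v$ with $v(0)=0$. Hence \eqref{young} holds for the whole family $\lambda\to0$. Taking for $F(\omega,u)$ the distance in $\Lip$ between $u$ and $v(\cdot,\omega)$, we get convergence in probability.
\end{proof}

\begin{remark}
In the plane, every sublevel $\oZ_a$ with $a>c_f$ is therefore the convex hull of slopes which have a unique corrector. If the stable norm $\phi_a$ is differentiable away from $0$, every point of $\partial\oZ_a$ is extreme. In particular, if the law of $H$ is invariant under simultaneous rotations of $x$ and $p$, then every $P$ outside the flat part has a unique exact corrector.
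\end{remark}

We next show that part (ii) fails in all higher dimensions.

\begin{theorem}\label{space}
Let $N\geq3$, let $V$ be the smooth almost periodic function \eqref{V}, and let
\[
H(x,p,\omega)=\frac{|p|^2}{V(x,\omega)^2}.
\]
Then $H$ satisfies {\rm(H1)--(H5)}, $\oH(P)=|P|_\infty^2$, and no $P\neq0$ has an exact corrector.
\end{theorem}

\begin{proof}
The assumptions are clearly met. By \eqref{rough}, $\phi_1=|\cdot|_1$, and the formula for $\oH$ follows by homogeneity. Again by homogeneity, it suffices to exclude a corrector $v$ when $|P|_\infty=1$. Assume that there is one.

\smallskip
{\em Step 1: choice of $\omega$.} Put $z_k=L_k\uno$. As $z_k\in\Gamma_k$, its image in the compact group $\Omega$ tends to $0$. By Lusin's Theorem, $F\circ\tau_{z_k}\to F$ in probability for every measurable $F:\Omega\to\Lip$. We apply this to $v-v(0)$ and use the stationarity of the increments. There is a deterministic infinite set $\mathcal K$ of indices such that a.s.
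\begin{equation}\label{recur}
\lim_{\mathcal K\ni k\to\infty}\big(v(x+z_k)-v(y+z_k)\big)=v(x)-v(y)\qquad\hbox{for all $x,y$}.
\end{equation}
This property survives the translation by $\omega_0$, so we may use the notation of Section \ref{ap}.

Given $n_{k-1}$, the coordinates of $n_k/L_k$ are independent. Each is uniform on a progression in $\R/2\Z$ with step at most $\rho_k/3$. Each of the events $f_k(0)=1$ and $f_k(0)=-1$ has therefore conditional probability at least $3^{-3}$. So a.s.\ both occur for infinitely many $k\in\mathcal K$.

With probability at least $1-16N\sum_k\rho_k=1/2$, all coordinates of $n_k/L_k$ are at distance at least $3\rho_k$ from $\frac12\Z$, for every $k$. On this event, by \eqref{scales}, any sum of at most three vectors $L_jz$, with $z\in\Z^N$ and $|z|_\infty\leq2$, is regular.

We fix an $\omega$ with all these properties, for which moreover $v$ is sublinear and $u=\langle P,\cdot\rangle+v$ solves $|Du|=V$.

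\smallskip
{\em Step 2: propagation of the color.} Let $X$ consist of $0$, the points $z_j$ and the points $z_j+z_k$. For $x\in X$, apply \eqref{type} with $x'=x\pm2L_me_i$ at scale $m$. The sum vanishes. Dividing by $L_m$ and letting $m\to\infty$, we get $\theta(x)=P$. So on $X$ inequality \eqref{type} holds for $v$, without the linear term.

Let $\nu=\nu(0)$. Suppose that $x,x'\in X$ and $m\geq1$ satisfy
\[
|x'-x|_\infty\leq2L_m,\qquad f_m(x)=-\nu,\qquad f_m(x')=\nu,\qquad\nu(x)=\nu .
\]
We claim that
\begin{equation}\label{rule}
v(x')-v(x)\leq-1\qquad\hbox{and}\qquad\nu(x')=\nu .
\end{equation}
Indeed,
\[
\nu\sum_{j\leq m}\Lambda^j\big(f_j(x')-f_j(x)\big)\geq2\Lambda^m-2\sum_{j<m}\Lambda^j\geq\Lambda^m\geq Cm+1,
\]
which gives the first assertion. If $\nu(x')=-\nu$, then \eqref{type} at $x'$ would give $v(x)-v(x')\leq-1$ as well, which is absurd.

\smallskip
{\em Step 3: conclusion.} Take $j<k$ in $\mathcal K$ with $f_j(0)=f_k(0)=-\nu$. Translation by $z_j$ reverses the sign of $f_j$, and translation by $z_k$ reverses the signs of both $f_j$ and $f_k$. Also $f_k(z_j)=f_k(0)$. We can thus apply \eqref{rule} three times:
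\begin{itemize}
\item to the pair $(0,z_j)$ with $m=j$, which gives $v(z_j)-v(0)\leq-1$;
\item to the pair $(0,z_j+z_k)$ with $m=k$, which gives $\nu(z_j+z_k)=\nu$;
\item to the pair $(z_j+z_k,z_k)$ with $m=j$, which gives $v(z_j+z_k)-v(z_k)\geq1$.
\end{itemize}
Keeping $j$ fixed and letting $k\to\infty$, we contradict \eqref{recur}.
\end{proof}

\begin{remark}
When $P$ is a vertex of the cube $\oZ_1$, generalized correctors do exist, by Proposition \ref{weak}. For almost every $\omega$ the cell problem then has sublinear solutions, but there is no measurable selection of them with stationary increments. The same proposition shows that $v_\lambda-v_\lambda(0)$ does not converge in probability along any sequence $\lambda\to0$.
\end{remark}

We close with a variant of an example from \cite{LS}. It shows that the negative alternative in Theorem \ref{plane}(i) occurs also outside the flat part.

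\begin{example}
Let $W$ be a bounded, continuous, stationary ergodic function of one variable, everywhere positive and with infimum $0$. On $\R^2$ let $H=|p|^2-W(x_2,\omega)^2$, so that $c_f=0$, and take $P=e_1$.

The subsolutions $x_1\pm\int_0^{x_2}W$ show that $e_1\pm\EE(W)e_2\in\oZ_1$. Horizontal lines on which $W$ is small give $\phi_a(e_1)\leq\sqrt a$. Hence $\oH(P)=1>c_f$, and $P$ is not an extreme point of $\oZ_1$.

The null function is an admissible subsolution of \eqref{cell} and is strict at every point, so $\A_P=\emptyset$. There is no exact corrector for $P$, although each endpoint of the edge of $\oZ_1$ through $P$ has a unique one.
\end{example}

\appendix
\section{}

\noindent{\bf Proof of Proposition \ref{weak}.} We follow the idea of \cite{CS}. By uniqueness, $v_\lambda(x+z,\omega)=v_\lambda(x,\tau_z\omega)$. The random variables $b_\lambda=-\lambda v_\lambda(0)$ are uniformly bounded.

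Let $v$ be an admissible subsolution, $0<\eps\leq1$, and $M=\sup_x(v(x)-\eps|x|)$. By (H2) and (H3), $H$ has a Lipschitz constant $A$ in $p$ on $B_{\kappa+1}$, uniformly in $(x,\omega)$. The function
\[
v(x)-\eps|x|-M-(c+A\eps)/\lambda
\]
is a subsolution of \eqref{disc} and tends to $-\infty$ at infinity. By comparison it lies below $v_\lambda$. Evaluating at $0$, we obtain $\limsup_{\lambda\to0}b_\lambda\leq c$ a.s.

The random variables $(v_\lambda-v_\lambda(0),b_\lambda)$ take values in a compact metric space. By the compactness theorem for Young measures \cite{Va}, along a subsequence their joint laws with $\omega$ converge, in the sense of \eqref{young}, to the law of a triple $(\omega,u,b)$. Let $\mu$ be the law of $(\omega,u)$. It has first marginal $\PP$, it is translation invariant, and $\EE u(z)=0$ for all $z$, since these properties hold before the limit. Moreover $b\leq c$. By the stability of viscosity solutions, $u$ solves $H(x,Du,\omega)=b$ a.s. In particular $b\geq c_f$.

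By the ergodic theorem, $Du(R\,\cdot)$ a.s.\ converges weakly$^*$, as $R\to\infty$, to a constant vector $Q$, possibly random. Thus $u(Rx)/R\to\langle Q,x\rangle$ locally uniformly, and $\EE Q=0$. Theorem \ref{known}(i),(ii) give $\langle Q,\cdot\rangle\leq\phi_a$ for every rational $a>b$. Hence $\oH(Q)\leq b\leq c$.

So $Q$ takes values in $\oZ$ and its mean is an extreme point of this set, which forces $Q=0$ a.s. Then $u$ is sublinear and $c=\oH(0)\leq b\leq c$. This means that $\mu$ is a generalized corrector.\qed

\begin{thebibliography}{99}

\bibitem{AH} \textsc{D. Ahlberg, C. Hoffman,} Random coalescing geodesics in first--passage percolation. arXiv:1609.02447.

\bibitem{AW} \textsc{S.E. Alm, J.C. Wierman,} Inequalities for means of restricted first--passage times in percolation theory. {\em Combin. Probab. Comput.} {\bf 8} (1999), 307--315.

\bibitem{BCK} \textsc{Y. Bakhtin, E. Cator, K. Khanin,} Space--time stationary solutions for the Burgers equation. {\em J. Amer. Math. Soc.} {\bf 27} (2014), 193--238.

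\bibitem{Ba} \textsc{V. Bangert,} Geodesic rays, Busemann functions and monotone twist maps. {\em Calc. Var. Partial Differential Equations} {\bf 2} (1994), 49--63.

\bibitem{CS} \textsc{P. Cardaliaguet, P.E. Souganidis,} On the existence of correctors for the stochastic homogenization of viscous Hamilton--Jacobi equations. {\em C. R. Math. Acad. Sci. Paris} {\bf 355} (2017), 786--794.

\bibitem{DH} \textsc{M. Damron, J. Hanson,} Busemann functions and infinite geodesics in two--dimensional first--passage percolation. {\em Comm. Math. Phys.} {\bf 325} (2014), 917--963.

\bibitem{DS1} \textsc{A. Davini, A. Siconolfi,} Exact and approximate correctors for stochastic Hamiltonians: the 1--dimensional case. {\em Math. Ann.} {\bf 345} (2009), 749--782.

\bibitem{DS} \textsc{A. Davini, A. Siconolfi,} A metric analysis of critical Hamilton--Jacobi equations in the stationary ergodic setting. arXiv preprint (July 2009).

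\bibitem{DS2} \textsc{A. Davini, A. Siconolfi,} Weak KAM theory topics in the stationary ergodic setting. {\em Calc. Var. Partial Differential Equations} {\bf 44} (2012), 319--350.

\bibitem{FS} \textsc{A. Fathi, A. Siconolfi,} PDE aspects of Aubry--Mather theory for quasiconvex Hamiltonians. {\em Calc. Var. Partial Differential Equations} {\bf 22} (2005), 185--228.

\bibitem{He} \textsc{G.A. Hedlund,} Geodesics on a two--dimensional Riemannian manifold with periodic coefficients. {\em Ann. of Math.} {\bf 33} (1932), 719--739.

\bibitem{JRS} \textsc{C. Janjigian, F. Rassoul-Agha, T. Sepp\"al\"ainen,} Strong existence and uniqueness of the tilt--indexed Busemann process in the planar corner growth model. Preprint (2025).

\bibitem{LS} \textsc{P.L. Lions, P.E. Souganidis,} Correctors for the homogenization of Hamilton--Jacobi equations in the stationary ergodic setting. {\em Comm. Pure Appl. Math.} {\bf 56} (2003), 1501--1524.

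\bibitem{RT} \textsc{F. Rezakhanlou, J.E. Tarver,} Homogenization for stochastic Hamilton--Jacobi equations. {\em Arch. Ration. Mech. Anal.} {\bf 151} (2000), 277--309.

\bibitem{So} \textsc{P.E. Souganidis,} Stochastic homogenization of Hamilton--Jacobi equations and some applications. {\em Asymptot. Anal.} {\bf 20} (1999), 1--11.

\bibitem{Va} \textsc{M. Valadier,} Young measures. In {\em Methods of Nonconvex Analysis}, Lecture Notes in Math. {\bf 1446}, Springer, Berlin, 1990, 152--188.

\end{thebibliography}
\end{document}
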